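# Explicit Weyl bounds for the planar Dirac operator and spectral collapse in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirac operator with infinite mass boundary conditions in a smooth bounded domain $\Omega\subset\mathbb R^n$. For a simply connected planar domain we prove that, at every energy and for every mass, the eigenvalue counting function differs from its Weyl term by at most an explicit multiple of the perimeter. In particular, consecutive positive eigenvalues are never further apart than $|\partial\Omega|/|\Omega|$. In dimension $n\ge4$ we prove that, on the contrary, any number of eigenvalues can be brought arbitrarily close to the mass at fixed volume. In large dimensions the same is true at fixed boundary area.

## 1. Introduction and main results

### 1.1. Motivations and state of the art

A relativistic particle of spin $\frac12$ confined to a region of space is described by the Dirac operator with infinite mass boundary conditions. In dimension two this operator models graphene quantum dots [BM, BFSV], and in dimension three it is the MIT bag operator. A basic question is how much of its spectrum is fixed by the geometry of the region.

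Lotoreichik and Ourmières-Bonafos [LO2] answered this question, in every dimension, for a shell of small half-width $\varepsilon$. The moduli of the eigenvalues behave like $\pi/(4\varepsilon)$, and curvature enters only in the corrections. The leading term is a fixed multiple of the ratio of boundary area to volume. It is natural to ask whether these two quantities control the spectrum of a general domain, outside any asymptotic regime.

For the first positive eigenvalue of a planar domain much is known. A lower bound is proved in [BFSV] and upper bounds in [LO1, ABLO, DMS]. The Faber–Krahn inequality conjectured in [ABLO] has been proved for simply connected domains by Ammari and Qiu [AQ]. Its three-dimensional analogue is conjectured in [AMSV].

Much less is known about the rest of the spectrum. Low eigenvalues are explored numerically in [ABK]. For the massless operator, Berry and Mondragon [BM] predicted a counting function $E^2|\Omega|/(4\pi)$ with no perimeter correction, and a proof of the leading term can be found in [Z]. Remainder estimates of order $E$ belong to microlocal analysis [I], and their constants depend on the regularity of the boundary in a non-explicit way. We know of no published two-sided estimate that holds at all energies and has the Weyl term as its leading part. Bracketing and Pólya's tiling argument [P] are not available, because inserting a wall does not act monotonically on the quadratic form.

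We prove such an estimate in the plane, and we show that it has no counterpart in high dimensions.

### 1.2. The Dirac operator in a bounded domain

Let $\Omega\subset\mathbb R^n$ be a bounded domain with $C^\infty$ boundary and outer unit normal $\nu$. Set $N=2^{\lfloor (n+1)/2\rfloor}$ and let $\alpha_1,\dots,\alpha_{n+1}$ be hermitian $N\times N$ matrices with $\alpha_j\alpha_k+\alpha_k\alpha_j=2\delta_{j,k}$. We write
$$\beta=\alpha_{n+1},\qquad \Gamma(x)=\sum_{j=1}^nx_j\alpha_j,\qquad D=-i\sum_{j=1}^n\alpha_j\partial_j .$$
For $m\ge0$ we consider
$$\mathscr D_\Omega=D+m\beta,\qquad \operatorname{dom}\mathscr D_\Omega=\{\psi\in H^1(\Omega;\mathbb C^N):-i\beta\Gamma(\nu)\psi=\psi\text{ on }\partial\Omega\}.$$
This operator is self-adjoint with compact resolvent [BB, Thm. 4.11 and Ex. 4.20], and its spectrum does not meet $[-m,m]$ (see §2.1). Let $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\dots$ be its positive eigenvalues, counted with multiplicity, and set
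$$\mathcal N(E)=\#\{p:\lambda_p(\Omega)<E\}.$$

Our main result is the following.

**Theorem 1.1.** *Let $n=2$ and let $\Omega$ be simply connected. For all $m\ge0$ and all $E>m$,*
$$(E^2-m^2)|\Omega|-(E+m)|\partial\Omega|\ \le\ 4\pi\mathcal N(E)\ <\ (E^2-m^2)|\Omega|+(E-m)|\partial\Omega| .$$

For $m=0$ this gives
$$\Big|\mathcal N(E)-\frac{E^2|\Omega|}{4\pi}\Big|\le\frac{E\,|\partial\Omega|}{4\pi}.\tag{1.1}$$
The unit disk has $\lambda_1=1.434\ldots$ [ABLO]. Letting $E\uparrow\lambda_1$ there shows that the right-hand side of (1.1) cannot be multiplied by a constant smaller than $0.71$.

The theorem locates every eigenvalue.

**Corollary 1.2.** *In the setting of Theorem 1.1, put $h=|\partial\Omega|/|\Omega|$ and*
$$t_p=\sqrt{\Big(m+\frac h2\Big)^2+\frac{4\pi p}{|\Omega|}}-\frac h2,\qquad p\ge0 .$$
*Then for all $p\ge1$,*
$$t_p\le\lambda_p\le t_{p-1}+h,\qquad \lambda_{p+1}-\lambda_p\le h,$$
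*and the multiplicity of $\lambda_p$ is at most $\lambda_p|\partial\Omega|/(2\pi)$.*

When $m\to\infty$ with $E^2-m^2$ fixed, the perimeter term in the upper bound disappears. Applying Proposition 3.1 to compactly supported functions then yields Pólya's inequality for the Dirichlet Laplacian in a simply connected planar domain. No priority is claimed for this limiting case. Our subject is the operator with finite mass, for which both bounds are non-trivial.

The second result shows that high dimensions behave in the opposite way.

**Theorem 1.3.** *Let $n\ge4$, $m\ge0$ and $p\ge1$. Among smooth bounded domains diffeomorphic to a ball,*
$$\inf\{\lambda_p(\Omega):|\Omega|=1\}=m .$$
*Moreover, there is an absolute constant $n_0$ such that for $n\ge n_0$, in the same class,*
$$\inf\{\lambda_p(\Omega):|\partial\Omega|=1\}=m .$$

Thus for $n\ge4$ no inequality of Faber–Krahn or Li–Yau type holds, whatever the constant. For $n\geq n_0$ the counting function has no upper bound in terms of volume and boundary area together. We do not compute $n_0$. Our methods leave open both dimension three and planar domains with holes.

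The proof of Theorem 1.1 starts by writing $\mathcal N(E)$ as the index of a scalar quadratic form, following [DES, ABLO]. We then regard a scalar function as the first component of a section of $\Omega\times\mathbb C^K$. This bundle carries a connection, modelled on the ladder of the first $K$ Landau levels, whose curvature has rank one. The Bochner identity of the connection reduces both bounds to counting (anti)holomorphic sections with boundary values in a given subspace. This count is the index of a Toeplitz operator. The count is in the spirit of [AC, APS], and the duality step in the upper bound is that of Hörmander [H]. The connection introduces a magnetic field of order $1/K$, which disappears as $K\to\infty$.

The proof of Theorem 1.3 uses homogenization with oscillating test functions, as in [CM]. Small holes act as a mass. A dilute array of *chiral* mass distributions in $\mathbb R^4$ acts as a mass together with a small electrostatic potential. A symmetry of the equation allows this effect to be iterated until it cancels the confinement energy. Amplifying a small gain over many scales is an idea familiar from Wolff's counterexamples [W].

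### 1.3. Organization of the paper

Section 2 collects Green's formula and two facts about operators on a closed curve. Section 3 contains the reduction to a quadratic form and the Bochner identity. Theorem 1.1 and Corollary 1.2 are proved in Section 4, and Theorem 1.3 in Section 5.

## 2. Preliminaries

Inner products are linear in the first argument. We write $\|\cdot\|$ and $\|\cdot\|_\partial$ for the norms of $L^2(\Omega)$ and $L^2(\partial\Omega)$. In §2.1 the dimension is arbitrary. In §2.2 and §2.3, $\Omega\subset\mathbb C$ is simply connected.

### 2.1. Green's formula

We decompose spinors as $\psi=u+v$ with $\beta u=u$ and $\beta v=-v$, and call $u$ the upper component. The operator $D$ exchanges the two components, and the boundary condition reads $-i\Gamma(\nu)v=u$. Hence for $\psi\in\operatorname{dom}\mathscr D_\Omega$ and every upper spinor $u'\in H^1$,
$$\langle Dv,u'\rangle=\langle v,Du'\rangle+\langle u,u'\rangle_\partial .\tag{2.1}$$
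Taking $u'=u$ gives
$$\operatorname{Re}\langle\mathscr D_\Omega\psi,\beta\psi\rangle=m\|\psi\|^2+\tfrac12\|\psi\|_\partial^2 .\tag{2.2}$$
By (2.2), an eigenfunction with eigenvalue in $[-m,m]$ would vanish on $\partial\Omega$. Its extension by zero would be an $L^2$ eigenfunction of the free Dirac operator in $\mathbb R^n$, which is impossible.

### 2.2. Toeplitz operators

A Riemann map from the unit disk onto $\Omega$ extends to a diffeomorphism of the closures. We use it to parametrize $\partial\Omega$ by $t\in\mathbb R/2\pi\mathbb Z$.

Let $H_+$ and $H_-$ be the subspaces of $L^2(\mathbb R/2\pi\mathbb Z;\mathbb C^K)$ spanned by the modes $e^{ikt}$ with $k\ge0$ and $k\le-1$, respectively. Let $\Pi_\pm$ be the orthogonal projections onto them. Smooth elements of $H_+$ extend to holomorphic functions in $C^\infty(\overline\Omega)$. Smooth elements of $e^{it}H_-$ extend to antiholomorphic ones.

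**Lemma 2.1.** *Let $\sigma$ be a smooth loop of invertible $K\times K$ matrices, and let $\kappa$ be the winding number of $\det\sigma$. Then $\Pi_\pm\sigma:H_\pm\to H_\pm$ is Fredholm of index $\mp\kappa$. If $g\in H_\pm$ and $\Pi_\pm\sigma g$ is smooth, then $g$ is smooth.*

*Proof.* The first assertion is the Gohberg–Krein index theorem [BS, Ch. 2]. For the second, the commutator $[\Pi_\pm,\sigma]$ has a smooth kernel, so $\sigma g=\Pi_\pm\sigma g-[\Pi_\pm,\sigma]g$ is smooth. ∎

### 2.3. A first-order operator on the boundary

Let $s$ denote the counterclockwise arc length on $\partial\Omega$. For a smooth hermitian $K\times K$ matrix function $B$ on $\partial\Omega$, set
$$\mathfrak b_B[w]=\int_{\partial\Omega}\langle(2i\partial_s+B)w,w\rangle\,ds,\qquad \theta(B)=-\frac1{4\pi}\int_{\partial\Omega}\operatorname{tr}B\,ds .$$

**Lemma 2.2.** *There is a smooth loop $\mathcal V$ of unitary matrices with the following properties.*

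1. *For smooth $w$, one has $\mathfrak b_B[w]\le0$ if $\mathcal Vw\in H_+$, and $\mathfrak b_B[w]\ge0$ if $\mathcal Vw\in H_-$.*
2. *The winding number $\kappa$ of $\det\mathcal V$ satisfies $\theta(B)-K\le\kappa<\theta(B)$.*

*Proof.* With $\widetilde B=B\,ds/dt$ we have $\mathfrak b_B[w]=\int_0^{2\pi}\langle(2i\partial_t+\widetilde B)w,w\rangle\,dt$. Let $\mathcal U$ be a unitary solution of $\mathcal U'=\frac i2\widetilde B\,\mathcal U$. The monodromy is unitary, so we can choose $\mathcal U(0)$ such that
$$\mathcal U(t+2\pi)=\mathcal U(t)e^{-2\pi i\Delta},\qquad \Delta=\operatorname{diag}(\delta_1,\dots,\delta_K),\qquad 0<\delta_j\le1 .$$
Then $\mathcal V(t)=e^{-it\Delta}\mathcal U(t)^{-1}$ is periodic, and $\mathcal V(2i\partial_t+\widetilde B)\mathcal V^{-1}=2i\partial_t-2\Delta$. If $\mathcal Vw=\sum_k y(k)e^{ikt}$, it follows that
$$\mathfrak b_B[w]=-4\pi\sum_{j=1}^K\sum_{k\in\mathbb Z}(k+\delta_j)|y_j(k)|^2 ,$$
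which gives (1). Liouville's formula for $\det\mathcal U$ gives $\kappa=\theta(B)-\sum_j\delta_j$, which gives (2). ∎

## 3. Quadratic forms

We fix $E>m$ and set
$$a=E+m,\qquad b=E-m .$$
In §3.1 we express $\mathcal N(E)$ through a quadratic form, in any dimension. In §3.2 we establish the planar identity that controls this form.

### 3.1. Reduction to the upper component

For an upper spinor $u\in H^1(\Omega)$ define
$$\mathfrak q_E[u]=\frac1a\|Du\|^2+\|u\|_\partial^2-b\|u\|^2 .$$
The next statement is a version of the min-max principles of [DES, ABLO]. See also [Z] for $n=2$ and $m=0$.

**Proposition 3.1.** *$\mathcal N(E)$ is the maximal dimension of a space of upper spinors in $C^\infty(\overline\Omega)$ on which $\mathfrak q_E$ is negative definite.*

*Proof.* By density we may work with $H^1$ spinors. For $u\in H^1$ and $v\in L^2$ put
$$\mathfrak d[u+v]=\|u\|_\partial^2+2\operatorname{Re}\langle Du,v\rangle-2m\|v\|^2 .$$
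By (2.1), the associated sesquilinear form satisfies $\mathfrak d(\psi,\psi')=\langle(\mathscr D_\Omega-m)\psi,\psi'\rangle$ whenever $\psi\in\operatorname{dom}\mathscr D_\Omega$.

*Step 1.* For $\psi=u+v\in\operatorname{dom}\mathscr D_\Omega$, completing the square gives
$$\mathfrak q_E[u]=\langle(\mathscr D_\Omega-E)\psi,\psi\rangle+\frac1a\|Du-av\|^2 .$$
Here $Du-av$ is the lower component of $(\mathscr D_\Omega-E)\psi$. Let $\psi=\sum c_j\psi_j\neq0$ be a combination of orthonormal eigenfunctions with eigenvalues in $(m,E)$, and set $d_j=E-\lambda_j\in(0,a)$. Then
$$\mathfrak q_E[u]\le\sum_j\Big(\frac{d_j^2}{a}-d_j\Big)|c_j|^2<0 .$$
In particular $u\ne0$. So the maximal dimension is at least $\mathcal N(E)$.

*Step 2.* Conversely, given an upper spinor $u$, set
$$v=\frac{Du}a,\qquad f=b(u+v),\qquad \psi=(\mathscr D_\Omega-m)^{-1}f=\tilde u+\tilde v,\qquad \psi'=u+\tilde v .$$
Expanding $\mathfrak d[\psi'-\psi]=\|u-\tilde u\|_\partial^2\ge0$ yields
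$$\langle f,\psi\rangle\ge2\operatorname{Re}\langle f,\psi'\rangle-\mathfrak d[\psi']=2b\|u\|^2-\|u\|_\partial^2+2m\|\tilde v-v\|^2-2m\|v\|^2 .$$
Therefore
$$\langle f,(\mathscr D_\Omega-m)^{-1}f\rangle-\frac1b\|f\|^2\ge-\mathfrak q_E[u].$$
The map $u\mapsto f$ is linear and injective. A negative subspace of dimension $d$ thus produces $d$ eigenvalues of the compact operator $(\mathscr D_\Omega-m)^{-1}$ above $1/b$. These correspond to $d$ eigenvalues of $\mathscr D_\Omega$ in $(m,E)$. ∎

For fixed $b$, the form $\mathfrak q_E$ is non-increasing in $m$. Hence
$$0<\lambda_p(\Omega)-m\le\lambda_p(\Omega)\big|_{m=0}.\tag{3.1}$$

### 3.2. A Bochner identity with curvature of rank one

Let $n=2$. We identify $\mathbb R^2$ with $\mathbb C$ and write $\partial=\partial_z$, $\bar\partial=\partial_{\bar z}$. With $\alpha_1,\alpha_2,\beta$ the Pauli matrices, an upper spinor is a scalar function and $\|Du\|=\|2\bar\partial u\|$. Any other choice of the matrices reduces to this one by a unitary transformation and possibly a reflection of $\Omega$.

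Fix an integer $K\ge2$. Let $e_1,\dots,e_K$ be the canonical basis of $\mathbb C^K$, and let $P$ be the orthogonal projection onto $e_1$. Define a weighted shift $T$ by
$$Te_j=c_je_{j+1},\quad c_j=\sqrt{ab\,(1-j/K)}\quad(1\le j<K),\qquad Te_K=0 .$$
Then $T^*T-TT^*=ab\,P-ab/K$. On $C^\infty(\overline\Omega;\mathbb C^K)$ we introduce
$$X=2\bar\partial+T-\eta z,\qquad Y=2\partial-T^*+\eta\bar z,\qquad \eta=\frac{ab}{4K}.$$
On $\partial\Omega$ we set
$$M=\bar\nu T+\nu T^*-2\eta\operatorname{Re}(\bar\nu z).$$

**Proposition 3.2.** *The following holds for $w=(w_1,\dots,w_K)\in C^\infty(\overline\Omega;\mathbb C^K)$.*

1. *$\|Xw\|^2=\|Yw\|^2+ab\|w_1\|^2+\mathfrak b_M[w]$.*
2. *$\theta(M+\gamma P)=\frac1{4\pi}\big(ab|\Omega|-\gamma|\partial\Omega|\big)$ for all $\gamma\in\mathbb R$.*
3. *$(Xw)_1=(2\bar\partial-\eta z)w_1$. If $Yw=0$ and $w_1=0$, then $w=0$.*
4. *The matrices $F=\exp(-\frac12\bar zT+\frac12\eta|z|^2)$ and $G=\exp(\frac12zT^*-\frac12\eta|z|^2)$ have positive determinants, and $X(Fw)=2F\bar\partial w$, $Y(Gw)=2G\partial w$.*

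*Proof.* The formal adjoint of $X$ is $-Y$, and
$$XY-YX=4\eta+T^*T-TT^*=ab\,P .$$
Integration by parts gives
$$\|Xw\|^2=-\langle YXw,w\rangle+\langle\bar\nu Xw,w\rangle_\partial,\qquad \|Yw\|^2=-\langle XYw,w\rangle+\langle\nu Yw,w\rangle_\partial .$$
Since $2\bar\nu\bar\partial=\partial_\nu+i\partial_s$ and $2\nu\partial=\partial_\nu-i\partial_s$, we have $\bar\nu X-\nu Y=2i\partial_s+M$. Subtracting the two identities proves (1).

Point (2) follows from $\operatorname{tr}T=0$ and $\int_{\partial\Omega}\operatorname{Re}(\bar\nu z)\,ds=2|\Omega|$.

For (3), note that $(Tw)_1=0$. Moreover, $Yw=0$ implies $c_jw_{j+1}=(2\partial+\eta\bar z)w_j$ with $c_j>0$ for $j<K$.

Point (4) follows by differentiation and from $\operatorname{tr}T=0$. ∎

## 4. Proof of the main result

Throughout this section $\Omega\subset\mathbb C$ is simply connected. The upper bound comes from solving an equation for $X$, and the lower bound from the kernel of $Y$.

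### 4.1. An upper bound

**Proposition 4.1.** *One has $4\pi\mathcal N(E)<ab|\Omega|+b|\partial\Omega|$.*

*Proof.* By Proposition 3.1 there is a space $\mathcal S\subset C^\infty(\overline\Omega)$ of dimension $\mathcal N(E)$ on which $\mathfrak q_E$ is negative definite. As $\mathcal S$ is finite-dimensional and $\eta\to0$ when $K\to\infty$, we can fix $K$ such that
$$\frac1a\|(2\bar\partial+\eta z)u\|^2+\|u\|_\partial^2<b\|u\|^2\qquad\text{for all }u\in\mathcal S\setminus\{0\}.\tag{4.1}$$
Let $\mathcal V$ and $\kappa$ be given by Lemma 2.2 for $B=M-bP$. By Proposition 3.2(2), $4\pi\kappa<ab|\Omega|+b|\partial\Omega|$. It therefore suffices to prove that $\dim\mathcal S\le\kappa$.

If $w$ is smooth and $\mathcal Vw|_{\partial\Omega}\in H_-$, then $\mathfrak b_M[w]\ge b\|w_1\|_\partial^2$. Proposition 3.2(1) then gives
$$\|Xw\|^2\ge\|Yw\|^2+b\big(a\|w_1\|^2+\|w_1\|_\partial^2\big).\tag{4.2}$$

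*Step 1.* We show that $\mathcal T=\Pi_+\mathcal VF:H_+\to H_+$ is injective. An element $g$ of its kernel is smooth by Lemma 2.1, so it extends holomorphically to $\Omega$. The function $w=Fg$ satisfies $Xw=0$ and $\mathcal Vw|_{\partial\Omega}\in H_-$. By (4.2), $Yw=0$ and $w_1=0$, hence $w=0$ by Proposition 3.2(3).

Since $\det F>0$, the index of $\mathcal T$ is $-\kappa$. Thus its range is closed and has codimension $\kappa$.

*Step 2.* The equation $2\bar\partial g=f$ has a solution in $C^\infty(\overline\Omega)$ for every $f\in C^\infty(\overline\Omega)$: extend $f$ with compact support and convolve with $1/(2\pi z)$. By Proposition 3.2(4), we can therefore choose an antilinear map $u\mapsto w^u$ from $\mathcal S$ to $C^\infty(\overline\Omega;\mathbb C^K)$ with $Xw^u=\bar u\,e_1$.

Suppose that $\dim\mathcal S>\kappa$. Then there are $u\in\mathcal S\setminus\{0\}$ and $g\in H_+$ with $\Pi_+(\mathcal Vw^u|_{\partial\Omega})=\mathcal Tg$. Again $g$ is smooth and extends holomorphically. The function $w=w^u-Fg$ satisfies
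$$Xw=\bar u\,e_1,\qquad \mathcal Vw|_{\partial\Omega}\in H_- .$$
By (4.2),
$$a\|w_1\|^2+\|w_1\|_\partial^2\le\frac1b\|u\|^2 .\tag{4.3}$$

*Step 3.* The first component of the equation reads $(2\bar\partial-\eta z)w_1=\bar u$. Multiplying by $u$ and integrating by parts, we get
$$\|u\|^2=-\int_\Omega w_1\,(2\bar\partial+\eta z)u\,dx+\int_{\partial\Omega}\nu\,u\,w_1\,ds .$$
The Cauchy–Schwarz inequality, (4.1) and (4.3) now give
$$\|u\|^4\le\Big(\frac1a\|(2\bar\partial+\eta z)u\|^2+\|u\|_\partial^2\Big)\big(a\|w_1\|^2+\|w_1\|_\partial^2\big)<\|u\|^4 ,$$
a contradiction. ∎

### 4.2. A lower bound

**Proposition 4.2.** *For every $E'>E$ one has $4\pi\mathcal N(E')\ge ab|\Omega|-a|\partial\Omega|$.*

*Proof.* For $K\ge2$, let $\mathcal V$ and $\kappa$ be given by Lemma 2.2 for $B=M+aP$. The determinant of the loop $e^{it}\mathcal VG$ has winding number $\kappa+K$. By Lemma 2.1, the kernel of
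$$\Pi_-e^{it}\mathcal VG:H_-\to H_-$$
consists of smooth functions and has dimension at least
$$\kappa+K\ge\theta(M+aP)=\frac{ab|\Omega|-a|\partial\Omega|}{4\pi}.$$

For $g$ in this kernel, let $\tilde g$ be the antiholomorphic extension of $e^{it}g$, and put $w=G\tilde g$. Then $Yw=0$ and $\mathcal Vw|_{\partial\Omega}\in H_+$. In particular $\mathfrak b_M[w]\le-a\|w_1\|_\partial^2$.

By Proposition 3.2(3), the linear map $g\mapsto u:=w_1$ is injective. Points (1) and (3) of the same proposition give
$$\|(2\bar\partial-\eta z)u\|^2\le\|Xw\|^2\le ab\|u\|^2-a\|u\|_\partial^2 .$$
With $R=\max_{\overline\Omega}|z|$, it follows that
$$\mathfrak q_E[u]\le\frac1a\big(2\sqrt{ab}\,\eta R+\eta^2R^2\big)\|u\|^2 .$$

Finally, $\mathfrak q_{E'}[u]\le\mathfrak q_E[u]-(E'-E)\|u\|^2$. For $K$ large enough, $\mathfrak q_{E'}$ is therefore negative definite on the space of these functions $u$. Proposition 3.1 concludes the proof. ∎

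### 4.3. Proofs of Theorem 1.1 and Corollary 1.2

The upper bound in Theorem 1.1 is Proposition 4.1. The lower bound follows from Proposition 4.2 by letting $E\uparrow E'$.

For the corollary, let $\Phi(E)=|\Omega|(E-m)(E+m+h)$. This function increases on $[m,\infty)$ and satisfies $\Phi(t_p)=4\pi p$. Theorem 1.1 reads
$$\Phi(E-h)\le4\pi\mathcal N(E)<\Phi(E).$$
Letting $E\downarrow\lambda_p$ gives $\lambda_p\ge t_p$. Taking $E=\lambda_p$, where $\mathcal N(E)\le p-1$, gives $\lambda_p-h\le t_{p-1}$. Hence $\lambda_{p+1}\le t_p+h\le\lambda_p+h$.

The jump of $\mathcal N$ at $\lambda_p$ is at most
$$\frac{\Phi(\lambda_p)-\Phi(\lambda_p-h)}{4\pi}=\frac{\lambda_p|\partial\Omega|}{2\pi}.\qquad∎$$

## 5. Spectral collapse in higher dimensions

Let $n\ge4$. By (3.1) it suffices to prove Theorem 1.3 for $m=0$, which we assume from now on.

Let $\mathcal W$ be the set of products $\omega=\alpha_{j_1}\alpha_{j_2}\alpha_{j_3}\alpha_{j_4}$ with distinct indices in $\{1,\dots,n\}$. Note that $\mathcal W=-\mathcal W$. Each $\omega$ is a hermitian involution that commutes with $\beta$ and anticommutes with its four factors. For a given $\omega$ we write $y=(x_{j_1},\dots,x_{j_4})$ and $D_y=-i\sum_l\alpha_{j_l}\partial_{y_l}$.

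We shall show that holes can imitate the potentials $\beta e^{\sigma\omega}$ with $\sigma$ arbitrarily large. For $n=4$ one has $\beta\omega=\pm1$, so these are a mass $\cosh\sigma$ together with an electrostatic potential $\pm\sinh\sigma$.

### 5.1. A chiral cell

A *box* is a bounded open product of intervals. A *step function* is a finite combination of indicator functions of boxes.

**Lemma 5.1.** *There are a step function $\rho\ge0$ on $\mathbb R^4$ and constants $c_0,\sigma_0>0$, all independent of $n$, with the following property. For $\omega\in\mathcal W$ and $\sigma\in\mathbb R$, put $W=\rho\,\beta e^{\sigma\omega}$. Then there is a bounded matrix function $w\in H^1_{\rm loc}(\mathbb R^4)$ such that*
$$(D_y+W)w=0,\qquad w(y)=1+O(|y|^{-3}),\qquad\int_{\mathbb R^4}Ww\,dy=c_0\,\beta e^{(\sigma+\sigma_0)\omega}.$$

*Proof. Step 1.* Put $\xi_j=y_j-y_{j+1}$ and consider the quintic form
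$$I(\rho)=\int\frac{\det(\xi_1,\dots,\xi_4)}{|\xi_1|^4\cdots|\xi_4|^4}\prod_{j=1}^5\rho(y_j)\,dy_j .$$
The kernel is bounded by $\prod_j|\xi_j|^{-3}$, so the integral converges absolutely.

Suppose that $I$ vanished on all non-negative step functions. Polarizing on five small cubes, we would find that its symmetrized kernel vanishes at all quintuples of distinct points. The determinant is alternating in $y_1,\dots,y_5$, so the symmetrized kernel is
$$\det(\xi_1,\dots,\xi_4)\sum_{\pi\in S_5}\operatorname{sgn}\pi\prod_{j=1}^4A_{\pi(j)\pi(j+1)},\qquad A_{jk}=|y_j-y_k|^{-4}.$$
The sum is a non-zero polynomial in the ten variables $A_{jk}$. Indeed, the monomial $A_{12}A_{23}A_{34}A_{45}$ arises only from the identity and the reversal, and both are even. The edge lengths of non-degenerate simplices in $\mathbb R^4$ fill an open subset of $\mathbb R^{10}$. This contradiction shows that $I(\rho_0)\ne0$ for some step function $\rho_0\ge0$.

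After a reflection we may assume $I(\rho_0)>0$. For the even function $\rho_1(y)=\rho_0(y-y_*)+\rho_0(-y-y_*)$, one has $I(\rho_1)\to2I(\rho_0)$ as $|y_*|\to\infty$. We fix $y_*$ so that $I(\rho_1)>0$.

*Step 2.* Let $\sigma=0$ and $\rho=\delta\rho_1$ with $\delta>0$ small. The fundamental solution of $D_y$ is $\mathcal E(y)=i\Gamma(y)/(2\pi^2|y|^4)$. The equation $w=1-\mathcal E*(\rho\beta w)$ is solved by a Neumann series in $L^\infty$, and the solution has the required regularity and decay.

In the resulting series for $\int\rho\beta w$, the terms with an even number of factors $\rho$ vanish because $\rho$ is even. Therefore
$$\int\rho\beta w\,dy=\beta\sum_{k\ {\rm odd}}\int\frac{\Gamma(\xi_1)}{2\pi^2|\xi_1|^4}\cdots\frac{\Gamma(\xi_{k-1})}{2\pi^2|\xi_{k-1}|^4}\prod_{j=1}^k\rho(y_j)\,dy_j .$$
Each integral is a real combination of $1$, $\omega$ and the skew-hermitian products of two distinct factors of $\omega$. It is hermitian, as one sees by reversing the order of the variables. So only $1$ and $\omega$ remain.

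The coefficient of $\omega$ first appears for $k=5$, where it comes from $\det(\xi_1,\dots,\xi_4)$. Thus $\int\rho\beta w=\beta(A_0+A_1\omega)$ with
$$A_0=\delta\int\rho_1+O(\delta^3),\qquad A_1=\delta^5(2\pi^2)^{-4}I(\rho_1)+O(\delta^7).$$
These numbers do not depend on $n$. We fix $\delta$ so that $0<A_1<A_0$. Then $A_0+A_1\omega=c_0e^{\sigma_0\omega}$ with $c_0,\sigma_0>0$.

*Step 3.* For general $\sigma$, put $g=e^{\sigma\omega/2}$. Then $gD_yg=D_y$ and $g\beta g=\beta e^{\sigma\omega}$. Hence $g^{-1}wg$ has the stated properties. ∎

### 5.2. Homogenization

A *perforation* $\Omega'$ of $\Omega$ is obtained by removing finitely many disjoint closed balls contained in $\Omega$. Let $R_{\Omega'}$ be $(\mathscr D_{\Omega'}-i)^{-1}$, extended by zero to $L^2(\Omega)$. For a bounded hermitian potential $V$, let $R_V=(\mathscr D_\Omega+V-i)^{-1}$.

We say that $V$ is *attainable with area $A$* if $R_V$ is a norm limit of operators $R_{\Omega'}$ whose holes have total boundary area at most $A$. This property is preserved under norm convergence of $R_V$.

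**Proposition 5.2.** *Let $\Lambda=c_0^{-1}\int\rho$ and let $k\ge0$ be an integer. Let $Q$ run over finitely many disjoint boxes with closures in $\Omega$, and let $c_Q>0$, $\omega_Q\in\mathcal W$. Then*
$$V=\sum_Qc_Q\,\beta e^{k\sigma_0\omega_Q}\,1_Q\tag{5.1}$$
*is attainable with area $\Lambda^k\sum_Qc_Q|Q|$.*

*Proof.* We argue by induction on $k$, and treat the initial step and the inductive step together.

*Step 1: the approximating operators.* If $k=0$, put $d=n$, $y=x$, $c_*=|\mathbb S^{n-1}|$ and
$$w(y)=1+i\beta\Gamma(y)|y|^{-n},\qquad|y|\ge1 .$$
This function satisfies $Dw=0$ and the boundary condition of the exterior of the unit ball. If $k\ge1$, put $d=4$ and $c_*=c_0$, and take $y$, $W$, $w$ from Lemma 5.1 with $\omega=\omega_Q$ and $\sigma=(k-1)\sigma_0$.

For small $r>0$ define $\ell=\ell_Q$ by $c_*r^{d-1}=c_Q\ell^d$, so that $r/\ell\to0$. Tile $\mathbb R^d$ by cubes of side $\ell$, and keep those contained in the projection of $Q$ to the $y$ variables. Around the centre $y_*$ of each of them, do the following.

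- If $k=0$, remove the closed ball of radius $r$.
- If $k\ge1$, place the potential $r^{-1}W((y-y_*)/r)\,1_Q$.

Call the resulting operator $\mathscr H_r$ and its resolvent at $i$, extended by zero if $k=0$, $R_r$.

Let $\mathfrak m_r$ be the surface measure of the holes if $k=0$. If $k\ge1$, let it be the measure with density $\sum r^{-1}\rho((y-y_*)/r)1_Q$. Its total mass is at most $\sum c_Q|Q|$ in the first case and at most $\Lambda\sum c_Q|Q|$ in the second. For $k\ge1$ the new potential has the form (5.1) with $k-1$ in place of $k$. It therefore suffices to prove that $R_r\to R_V$ in norm.

Let $r\to0$ along a sequence, let $f_r\rightharpoonup f$ with $\|f_r\|\le1$, and put $\psi_r=R_rf_r$. Since $R_V$ is compact, it is enough to show that a subsequence of $\psi_r$ converges strongly to $R_Vf$. If $k=0$ we may assume that $f_r$ vanishes in the holes, because their volume tends to zero.

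*Step 2: compactness.* In a cube $Z$ of side $\ell$, the Hölder and Sobolev–Poincaré inequalities give
$$\int_{|y-y_*|<Cr}|\phi|^2dy\le C'\Big(r^2\|\nabla\phi\|^2_{L^2(Z)}+(r/\ell)^d\|\phi\|_{L^2(Z)}^2\Big).$$
We divide by $r$ and sum over the cubes. If $k=0$ we also use the trace inequality on a ball, and if $k\ge1$ we integrate in the remaining variables. This gives
$$\int|\phi|^2d\mathfrak m_r\le C\Big(\|\phi\|^2_{L^2(\cup Q)}+r\|\nabla\phi\|^2\Big).\tag{5.2}$$

Pairing the equation for $\psi_r$ with $\beta\psi_r$ and using (2.2), we get $\int|\psi_r|^2d\mathfrak m_r\le C$. Moreover, for $\phi\in\operatorname{dom}\mathscr D_\Omega$,
$$\langle\psi_r,(\mathscr D_\Omega+i)\phi\rangle+\int\langle h_r,\phi\rangle\,d\mathfrak m_r=\langle f_r,\phi\rangle ,\tag{5.3}$$
where $h_r=\beta\psi_r$ if $k=0$, and $h_r=\beta e^{\sigma\omega_Q}\psi_r$ in $Q$ if $k\ge1$.

Let $g$ be a unit vector in the spectral subspace $\{|\mathscr D_\Omega|>\Theta\}$, and take $\phi=(\mathscr D_\Omega+i)^{-1}g$. Then $\|\phi\|\le\Theta^{-1}$ and $\|\phi\|_{H^1}\le C$. By (5.2) and (5.3),
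$$|\langle\psi_r,g\rangle|\le C(\Theta^{-1}+r^{1/2}).$$
The complementary spectral subspace is finite-dimensional and $\Theta$ is arbitrary. Hence a subsequence of $\psi_r$ converges strongly to some $\psi$.

By (5.2), the limit of the middle term in (5.3) is bounded by $C\|\phi\|_{L^2(\cup Q)}$. Hence $\psi\in\operatorname{dom}\mathscr D_\Omega$, and $(\mathscr D_\Omega-i)\psi=f$ almost everywhere outside the boxes.

*Step 3: the limit inside a box.* Fix a smooth cut-off function $\zeta$ supported in $\{|y|<\frac12\}$ and equal to $1$ near $0$. In $Q$ set
$$w_r=1+\sum_{y_*}\zeta\Big(\frac{y-y_*}\ell\Big)\Big(w\Big(\frac{y-y_*}r\Big)-1\Big),$$
extended by zero in the holes if $k=0$. These functions are uniformly bounded and converge to $1$ in measure.

For $\phi\in C_0^\infty(Q)$, the spinor $w_r\phi$ belongs to $\operatorname{dom}\mathscr H_r$, and
$$\mathscr H_r(w_r\phi)=S_r\phi-i\sum_j\alpha_jw_r\partial_j\phi .$$
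The matrix $S_r$ comes only from the derivatives of $\zeta$. It is therefore bounded by $C\ell^{-1}(r/\ell)^{d-1}\le C$, and for small $r$ it is $\ell$-periodic on the support of $\phi$.

By the divergence theorem, the mean of $S_r$ over a cube equals $\ell^{-n}r^{n-1}|\mathbb S^{n-1}|\beta$ if $k=0$, and $\ell^{-4}r^3\int Ww$ if $k\ge1$. In both cases this is the value of $V$ in $Q$. Thus $\mathscr H_r(w_r\phi)\rightharpoonup(D+V)\phi$ weakly in $L^2$.

We can now pass to the limit in $\langle f_r,w_r\phi\rangle=\langle\psi_r,(\mathscr H_r+i)w_r\phi\rangle$. This gives $(D+V-i)\psi=f$ in $Q$. Hence $\psi=R_Vf$. ∎

**Corollary 5.3.** *Let $Q$ be a box with closure in $\Omega$, let $c>0$ and $\omega_1,\dots,\omega_J\in\mathcal W$. Then $V=c\beta\sum_je^{k\sigma_0\omega_j}1_Q$ is attainable with area $cJ\Lambda^k|Q|$.*

*Proof.* Cut $Q$ into thin slabs of equal width, and assign to them the values $cJ\beta e^{k\sigma_0\omega_j}$ in cyclic order. This gives bounded potentials $V_l$ of the form (5.1) that converge weakly-$*$ to $V$. One has
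$$R_{V_l}-R_V=-(1-R_{V_l}V_l)\,R_0(V_l-V)R_V .$$
The right-hand side tends to zero in norm because $R_0$ and $R_V$ are compact. ∎

### 5.3. Proof of Theorem 1.3

*Step 1: the potential.* Let $q=\lfloor n/2\rfloor\ge2$. The matrices $J_l=i\alpha_{2l-1}\alpha_{2l}$, $1\le l\le q$, are hermitian involutions that commute with each other and with $\beta$. Choose a unit vector $e$ with $\beta e=e$ and $J_le=\epsilon_le$, where $\epsilon_l=\pm1$. For $j<l$ put
$$\omega_{jl}=-\epsilon_j\epsilon_lJ_jJ_l\in\mathcal W .$$

For $k\in\mathbb N$ and a constant $c\ge1$ to be chosen, set $\tau=e^{k\sigma_0}$ and $\mathsf M=c\sum_{j<l}e^{k\sigma_0\omega_{jl}}$. Every $\omega_{jl}$ acts on $e$ as $-1$. For $i\le2q$, exactly $q-1$ of them act on $\alpha_ie$ as $+1$, and the others act as $-1$. Hence
$$\mathsf Me=\mu_0e,\qquad \mathsf M\alpha_ie=\mu_1\alpha_ie\quad(i\le2q),\qquad \mu_0=\binom q2\frac c\tau,\qquad\mu_1\ge\tau .$$

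Let $Q=(0,1)^n$ if $n$ is even, and $Q=(0,1)^{n-1}\times(0,\tau)$ if $n$ is odd. Choose a smooth convex domain $\Omega\supset\overline Q$ whose volume and boundary area are at most $C\tau$. We take $V=\beta\mathsf M1_Q$.

*Step 2: quasi-modes.* Let $\chi$ run over a fixed $p$-dimensional subspace of $C_0^\infty((0,1)^n)$, stretched by the factor $\tau$ in the last variable if $n$ is odd. With $D_\parallel=-i\sum_{j\le2q}\alpha_j\partial_j$, put
$$\psi=\chi e+\mu_1^{-1}D_\parallel(\chi e).$$
Then $\|\psi\|\ge\|\chi\|$, and
$$(D+V-\mu_0)\psi=(D-D_\parallel)(\chi e)+\mu_1^{-1}(D-\mu_0)D_\parallel(\chi e).$$
As soon as $\mu_0\le1$, the norm of the right-hand side is at most $C_1\|\chi\|/\tau$, where $C_1$ depends only on $n$ and $p$.

We fix $c=1+2C_1$. For large $k$, the spectral theorem shows that $\mathscr D_\Omega+V$ has at least $p$ eigenvalues in $(\mu_0/2,3\mu_0/2)$.

*Step 3: conclusion.* Put $\gamma=\max\{0,\sigma_0^{-1}\log\Lambda\}$, which does not depend on $n$. By Corollary 5.3 there is a perforation $\Omega'$ with
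$$\lambda_p(\Omega')\le C\tau^{-1},\qquad|\Omega'|\le C\tau,\qquad|\partial\Omega'|\le C\tau^{1+\gamma},$$
where $C$ is independent of $k$.

Join each hole to $\partial\Omega$ by a thin tube, with the tubes pairwise disjoint. Removing the tubes and smoothing gives a subdomain diffeomorphic to a ball. Since $n\ge3$, the removed volume and the added boundary area can be made arbitrarily small. By Proposition 3.1, applied to the restrictions of the same smooth test spinors, the three bounds persist with $2C$ in place of $C$. We keep the name $\Omega'$ for this subdomain.

As $k\to\infty$ we obtain
$$\lambda_p(\Omega')\,|\Omega'|^{1/n}\le C\tau^{-1+1/n}\longrightarrow0 .$$
If $n>\gamma+2$, we also obtain
$$\lambda_p(\Omega')\,|\partial\Omega'|^{1/(n-1)}\le C\tau^{-1+(1+\gamma)/(n-1)}\longrightarrow0 .$$
Both products are invariant under dilations. This proves Theorem 1.3 for $m=0$, and (3.1) gives it for all $m\geq0$. ∎

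## References

[ABK] P. R. S. Antunes, F. Bento, D. Krejčiřík, *Numerical optimisation of Dirac eigenvalues*, J. Phys. A 57 (2024).

[ABLO] P. R. S. Antunes, R. D. Benguria, V. Lotoreichik, T. Ourmières-Bonafos, *A variational formulation for Dirac operators in bounded domains. Applications to spectral geometric inequalities*, Comm. Math. Phys. 386 (2021).

[AC] Y. Aharonov, A. Casher, *Ground state of a spin-1/2 charged particle in a two-dimensional magnetic field*, Phys. Rev. A 19 (1979).

[AMSV] N. Arrizabalaga, A. Mas, T. Sanz-Perela, L. Vega, *Eigenvalue curves for generalized MIT bag models*, Comm. Math. Phys. 397 (2023).

[APS] M. F. Atiyah, V. K. Patodi, I. M. Singer, *Spectral asymmetry and Riemannian geometry I*, Math. Proc. Cambridge Philos. Soc. 77 (1975).

[AQ] H. Ammari, J. Qiu, *On the Dirac Faber–Krahn conjecture*, arXiv:2610.08665.

[BB] C. Bär, W. Ballmann, *Guide to elliptic boundary value problems for Dirac-type operators*, in Arbeitstagung Bonn 2013, Birkhäuser, 2016.

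[BFSV] R. D. Benguria, S. Fournais, E. Stockmeyer, H. Van Den Bosch, *Spectral gaps of Dirac operators describing graphene quantum dots*, Math. Phys. Anal. Geom. 20 (2017).

[BM] M. V. Berry, R. J. Mondragon, *Neutrino billiards: time-reversal symmetry-breaking without magnetic fields*, Proc. Roy. Soc. London A 412 (1987).

[BS] A. Böttcher, B. Silbermann, *Analysis of Toeplitz Operators*, 2nd ed., Springer, 2006.

[CM] D. Cioranescu, F. Murat, *A strange term coming from nowhere*, in Topics in the Mathematical Modelling of Composite Materials, Birkhäuser, 1997.

[DES] J. Dolbeault, M. J. Esteban, E. Séré, *On the eigenvalues of operators with gaps. Application to Dirac operators*, J. Funct. Anal. 174 (2000).

[DMS] J. Duran, A. Mas, T. Sanz-Perela, *A Payne–Weinberger inequality for quantum dot Dirac operators*, arXiv:2609.02325.

[H] L. Hörmander, *$L^2$ estimates and existence theorems for the $\bar\partial$ operator*, Acta Math. 113 (1965).

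[I] V. Ivrii, *Microlocal Analysis and Precise Spectral Asymptotics*, Springer, 1998.

[LO1] V. Lotoreichik, T. Ourmières-Bonafos, *A sharp upper bound on the spectral gap for graphene quantum dots*, Math. Phys. Anal. Geom. 22 (2019).

[LO2] V. Lotoreichik, T. Ourmières-Bonafos, *Spectral asymptotics of the Dirac operator in a thin shell*, arXiv preprint, July 2023.

[P] G. Pólya, *On the eigenvalues of vibrating membranes*, Proc. London Math. Soc. 11 (1961).

[W] T. Wolff, *Counterexamples with harmonic gradients in $\mathbb R^3$*, in Essays on Fourier Analysis in Honor of Elias M. Stein, Princeton University Press, 1995.

[Z] Y. Zhang, *Upper bounds for the number of zeros of Dirac eigenspinors on planar domains with infinite mass boundary conditions*, arXiv:2611.35629.
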